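\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\E{{\mathcal E}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\la{\lambda}
\def\pa{\partial}
\def\dist{{\rm dist}}

\begin{document}

\title[Uniform estimates and affine restriction]{Uniform $L^q$-estimates for oscillatory integrals in $\RR^n$ and an application to affine Fourier restriction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a van der Corput lemma in $n$ variables whose only hypothesis on a semialgebraic phase is a lower bound for its Hessian determinant. The conclusion is an $L^q$-estimate in the optimal range $2\le q\le 2n/(n-1)$. We apply it to arbitrary smooth hypersurfaces in $\RR^n$, without assuming convexity or finite type. Up to a factor $R^\ve$, the affine restriction conjecture holds in its full range for densities with semialgebraic amplitude and phase, and the affine Stein--Tomas inequality holds for all $L^2$-densities on semialgebraic sets. The case of arbitrary densities on arbitrary sets is not settled here.
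\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{IM1}, Ikromov and M\"uller proved uniform decay estimates for Fourier transforms of measures carried by finite type surfaces in $\RR^3$, together with an $L^p$-$L^2$ restriction theorem which they later completed in \cite{IM2}. Their results rest on Varchenko's adapted coordinates for functions of two variables. This article looks for substitutes in every dimension, using no invariant of the phase other than its Hessian determinant.

Let $n=d+1\ge2$, let $\vp$ be smooth and real-valued near $[0,1]^d$, and put $H:=\det\vp''$. The \emph{affine surface measure} on the graph of $\vp$ is $d\mu:=|H|^{1/(n+1)}dx$. We write
$$
\E f(\xi,\tau):=\int_{[0,1]^d}e^{-i(\xi\cdot x+\tau\vp(x))}f(x)\,dx,\qquad \widehat{g\,d\mu}:=\E\big(g|H|^{1/(n+1)}\big).
$$
By $Q_R$ we denote the cube $[-R,R]^k$, $R\ge2$, in whichever dimension $k$ is at hand.

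It is expected that, with respect to $\mu$, every hypersurface behaves like the paraboloid. In local form, the \emph{affine restriction conjecture} is the estimate
\begin{equation}\label{conj}
\|\widehat{g\,d\mu}\|_{L^{q_0}(Q_R)}\le C_\ve R^\ve\|g\|_{L^{q_0}(\mu)},\qquad q_0:=\frac{2n}{n-1}.
\end{equation}
Its $L^2$ case is the \emph{affine Stein--Tomas inequality} $L^2(\mu)\to L^{2(n+1)/(n-1)}(Q_R)$. Up to factors $R^\ve$, this is equivalent to
\begin{equation}\label{ST}
\int_X|\widehat{g\,d\mu}|^2\le C_\ve R^\ve|X|^{\frac2{n+1}}\|g\|^2_{L^2(\mu)}\qquad\text{for all measurable }X\subset Q_R.
\end{equation}
The planar theory goes back to Sj\"olin \cite{Sj}. For $n=3$, the $L^2$-estimate was proved by Carbery, Kenig and Ziesler \cite{CKZ} for homogeneous polynomials, and in the form \eqref{ST} by Li \cite{Li} for all smooth surfaces. For higher dimensions see Oberlin \cite{O}. One cannot simply damp the oscillatory integral by $|H|^{1/2}$ and interpolate. Large powers of the curvature do restore the optimal decay (Sogge and Stein \cite{SS}), but the power $1/2$ in general does not (Cowling, Disney, Mauceri and M\"uller \cite{CDMM}; see also \cite{G}).

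We shall prove \eqref{conj} when $g$ is semialgebraic in a suitable sense, and \eqref{ST} when $X$ is. A set has \emph{complexity at most $D$} if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$. No bound is imposed on the coefficients. The complexity of a function is that of its graph. A \emph{chirp of complexity $D$} is a function $1_Ee^{i\psi}$, where $E\subset Q_R$ and $\psi:E\to\RR$ have complexity at most $D$ and $|\psi|\le R^D$.

Our basic result is the following version of van der Corput's lemma.

\begin{thm}\label{vdc}
Let $n\ge1$ and $2\le q<\infty$ with $(n-1)q\le2n$, and put $\gamma:=1/2-1/q$. Let $v=1_Ee^{i\psi}$ be a chirp of complexity $D$ on $\RR^n$ such that $|\det\psi''|\ge\Lambda>0$ almost everywhere on $E$. Then, for all $\ve,N>0$,
\begin{equation}\label{main}
\|\hat v\|_{L^q(Q_R)}\le CR^\ve\Lambda^{-\gamma}|E|^{1/q}+CR^{-N},
\end{equation}
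where $C$ depends only on $n,q,D,\ve$ and $N$.
\end{thm}

\begin{remarks}{\rm
(a) Estimate \eqref{main} is what one would get by interpolating Plancherel's theorem with the bound $|\hat v|\le C\Lambda^{-1/2}$. That bound is true for $n=1$, but false for $n\ge2$, and so is \eqref{main} for $q>2n/(n-1)$; see Section \ref{sharp}.

(b) The question of what van der Corput's lemma should say in several variables is discussed by Carbery and Wright \cite{CW}. Pointwise bounds in terms of the Hessian determinant, such as those of Alazard, Burq and Zuily \cite{ABZ}, involve higher derivatives of the phase, a smooth amplitude and a worse power of $\Lambda$. In \eqref{main} the set $E$ may be thin and curved, and the eigenvalues of $\psi''$ may have any signs and sizes.}
\end{remarks}

As a first application we obtain \eqref{conj} for semialgebraic data.

\begin{thm}\label{data}
Let $\vp$ be any smooth function as above, and let $g=ae^{i\psi}$, where $a$ and $\psi$ are real functions on $[0,1]^d$ of complexity at most $D$ with $|a|,|\psi|\le R^D$. Then, for all $\ve,N>0$,
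$$
\|\widehat{g\,d\mu}\|_{L^{q_0}(Q_R)}\le CR^\ve\|g\|_{L^{q_0}(\mu)}+CR^{-N}.
$$
The constant $C$ depends only on $n,D,\ve,N$ and on bounds for finitely many derivatives of $\vp$.
\end{thm}

\begin{cor}\label{integr}
Let $S\subset\RR^n$ be a smooth hypersurface with Gaussian curvature $K$ and surface element $d\sigma$. Let $\eta\in C_0^\infty(S)$ and $\theta\ge1/(2n)$. Then the Fourier transform of $|K|^\theta\eta\,d\sigma$ lies in $L^q(\RR^n)$ for every $q>2n/(n-1)$.
\end{cor}

This includes the affine surface measure. The range of $q$ is the same as for the sphere, and it cannot be improved unless the measure vanishes \cite{AN}. For undamped measures on generic surfaces in $\RR^3$, compare the $L^4$-estimate of Erd\H{o}s and Salmhofer \cite{ES}.

In our second application the density is arbitrary.

\begin{thm}\label{sets}
Let $\vp$ be any smooth function as above, and let $X\subset Q_R$ have complexity at most $D$. Then \eqref{ST} holds for every $g\in L^2(\mu)$. The constant depends only on $n,D,\ve$ and on bounds for finitely many derivatives of $\vp$.
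\end{thm}

\begin{remarks}{\rm
(a) We do not prove \eqref{ST} for arbitrary sets $X$, since our constants depend on the complexity. What the two theorems show is that a counterexample to \eqref{ST} would need both a density and a set of unbounded complexity. In particular, the failure of pointwise decay in \cite{CDMM} does not turn into a counterexample with a chirp as density.

(b) Weighted estimates on sets of bounded complexity have recently been studied in the plane by Hao, Wang and Zhang \cite{HWZ}, in connection with the Mizohata--Takeuchi problem.

(c) Some of our tools are borrowed. Combining oscillatory integrals with the finiteness properties of semialgebraic sets, and averaging over a dilation of the phase, are ideas which appear in the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}. The class of functions in Section \ref{arbitrary} is a quantitative relative of the class studied in \cite{CCMRS}. That a Jacobian is a polynomial of low degree in the time variable is also the key to the theorem of Katz and Rogers \cite{KR}.}
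\end{remarks}

\section{Uniform estimates for oscillatory integrals with semialgebraic phase functions}\label{uniform}

This section is devoted to the proof of Theorem \ref{vdc}. A quantity is called \emph{bounded} if it is bounded in terms of the parameters on which $C$ may depend. It is called \emph{negligible} if it is $O(R^{-A})$, where $A$ can be made as large as we please at the cost of the bounded constants. We may assume that $\ve$ is small and $R$ is large, and we put $\rho:=R^\ve$. It suffices to prove \eqref{main} with an absolute power of $\rho$, times a power of $\log R$, in place of $R^\ve$.

We use freely that first order definitions and differentiation preserve bounded complexity, and that a semialgebraic function is smooth outside a closed semialgebraic null set \cite{BCR}. All semialgebraic objects below have bounded complexity.

\begin{lemma}\label{one}
{\rm(a)} Let $h(w,s)$, $s\in\RR$, be semialgebraic on a bounded set, with $|h|\le B$, and let $m$ be bounded. There are sets $Z(w)$ of bounded cardinality, depending semialgebraically on $w$ and containing the boundary of the fiber of the domain over $w$, such that outside $Z(w)$
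$$|\pa_s^ih(w,s)|\le CB\,\dist(s,Z(w))^{-i},\qquad i\le m.$$

{\rm(b)} Let $p$ be a real polynomial of degree at most $k$, $k\ge1$, and let $I$ be an interval. Then
$$|\{t\in I:|p(t)|\le\delta\sup_I|p|\}|\le C_k|I|\delta^{1/k}.$$
If the coefficient of $t^k$ has modulus at least $\sigma$, then $|\{|p|\le\Lambda\}|\le C_k(\Lambda/\sigma)^{1/k}$.
\end{lemma}

\begin{proof}
Choose $Z(w)$ so that, on each complementary interval of the fiber, $h$ is of class $C^{m+1}$ and each derivative of order at most $m+1$ vanishes either nowhere or identically. Then $|\pa_s^ih|$ is monotone there. So it is at least $|\pa_s^ih(w,s)|$ on an interval of length $\dist(s,Z(w))/2$ adjacent to $s$. Now (a) follows from the mean value theorem by induction on $i$. Part (b) is classical and follows by factoring $p$.
\end{proof}

For a $C^1$-function $b$ on a compact interval $[t_0,t_1]$, put $\|b\|_{BV}:=\sup|b|+\int|b'|$. If $g$ takes its values in this interval, then
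\begin{equation}\label{layer}
b(g)=b(t_0)+\int_{t_0}^{t_1}1_{\{g>t\}}\,b'(t)\,dt.
\end{equation}
If $g$ is semialgebraic, the sets $\{g>t\}$ have bounded complexity. By Minkowski's inequality, every estimate for chirps which is monotone in $|E|$ therefore remains valid for amplitudes $b(g)$, at the cost of a factor $\|b\|_{BV}$. Applying this also to $e^{i\psi}=e^{-iP}e^{i(\psi+P)}$, we obtain the following form of the theorem, which is the one used in the induction.

\begin{lemma}\label{amp}
Assume that Theorem \ref{vdc} holds in dimension $k$. Let $v=1_Ee^{i\psi}\prod_jb_j(g_j)$ be a chirp on $\RR^k$ multiplied by boundedly many amplitudes as above. Suppose that $|\det(\psi+P)''|\ge\Lambda$ almost everywhere on $E$, for some semialgebraic $P$ with $|P|\le B\le R$. Then, for every bounded $A$,
$$
\|\hat v\|_{L^q(Q_R)}\le C(1+B)\prod_j\|b_j\|_{BV}\,\big(\rho\,\Lambda^{-\gamma}|E|^{1/q}+R^{-A}\big).
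$$
\end{lemma}

We argue by induction on $n$. The statement is trivial for $n=0$, if the empty determinant and the measure of $\RR^0$ are taken to be $1$. Note that the condition on $q$ in dimension $n$ implies the one in dimension $n-1$. We shall use
\begin{equation}\label{gam}
\gamma q=q/2-1,\qquad\text{and}\qquad \gamma q\le1/(n-1)\ \text{ if }n\ge2.
\end{equation}

\subsection{Preliminary reductions}

Write $x=(w,s)\in\RR^{n-1}\times\RR$, and let $\zeta$ be the variable dual to $s$. After removing a null set, $E$ is open, $\psi$ is smooth on $E$, and $|\det\psi''|\ge\Lambda$ everywhere on $E$. Subsets of $E$ of negligible measure may be discarded. We fix a large bounded integer $m$.

By Lemma \ref{one}(a), $|\pa_s^2\psi|$ is at most a bounded power of $R$ outside a set of negligible measure. Splitting $E$ into $O(\log R)$ parts, we may thus assume that
$$
\beta\le|\pa_s^2\psi|\le2\beta\quad\text{for some }\beta\ge R^{-2},\qquad\text{or}\qquad|\pa_s^2\psi|\le\beta=R^{-2}.
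$$
Next we apply Lemma \ref{one}(a) to $\pa_s^2\psi$, and split again, also according to the length of the fibers. We are reduced to
$$
E=\{(w,s):w\in W,\ a(w)<s<b(w)\},\qquad8\ell\le b-a<16\ell,
$$
where $\ell$ is a constant and $|\pa_s^i\psi|\le C\beta\,\dist(s,\{a,b\})^{2-i}$ for $2\le i\le m$.

Let $\chi_0$ be smooth and increasing, with $\chi_0=0$ on $(-\infty,1/2]$ and $\chi_0=1$ on $[1,\infty)$, and put $\chi_1(y):=\chi_0(2y)-\chi_0(y)$. On $(a,b)$ we have
$$
1=\chi_0\Big(\frac{s-a}\ell\Big)\chi_0\Big(\frac{b-s}\ell\Big)+\sum_{\eta=\ell,\ell/2,\dots}\Big[\chi_1\Big(\frac{s-a}\eta\Big)+\chi_1\Big(\frac{b-s}\eta\Big)\Big].
$$
All but $O(\log R)$ terms live on a set of negligible measure. Let $\chi$ be one of the remaining terms, with $\eta:=\ell$ for the first one. It is supported in an interval $I(w)$ with semialgebraic endpoints, of length at most $16\eta$ and at distance at least $\eta/4$ from $a$ and $b$. On the $\eta/8$-neighborhood of $I(w)$,
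\begin{equation}\label{der}
|\pa_s^i\psi|\le C\beta\eta^{2-i}\qquad(2\le i\le m).
\end{equation}
For $w\in W$ and $|\zeta|\le R$, put
$$
V(w,\zeta):=\int e^{i(\psi(w,s)-\zeta s)}\chi(w,s)\,ds,
$$
and let $V:=0$ for $w\notin W$. Denoting by $\hat V$ the Fourier transform in $w$, we let
$$\mathcal N(V):=\int_{-R}^R\|\hat V(\cdot,\zeta)\|^q_{L^q(Q_R)}\,d\zeta.$$
Since $\eta|W|\le|E|$, it remains to show that, up to a negligible error,
\begin{equation}\label{goal}
\mathcal N(V)^{1/q}\le C\rho^{O(1)}\big(\Lambda^{-\gamma q}\eta|W|\big)^{1/q}.
\end{equation}
Here $|V|\le CR$. Hence the parts of $V$ which are pointwise negligible, or supported in a set of negligible measure, may be dropped.

\subsection{The case where $\beta\eta^2\ge\rho^4$}

In this case $\beta\le|\pa_s^2\psi|\le2\beta$, and $\rho\beta^{-1/2}\le\eta/16$. Put $\phi:=\psi-\zeta s$, and let $\chi_2\in C_0^\infty(-1,1)$ equal $1$ on $[-1/2,1/2]$. We may insert the factor $\chi_2(\pa_s\phi/(\rho\sqrt\beta))$ into the integral defining $V$. Indeed, after scaling $s$ by $\beta^{-1/2}$, the complementary integral has a phase whose derivative has modulus at least $\rho/2$. By \eqref{der}, the higher derivatives of this phase and the derivatives of the amplitude are bounded. So each integration by parts gains a factor $\rho^{-1}$.

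If the new integrand does not vanish at $s$, then $\pa_s\phi$ has a zero $s_0=s_0(w,\zeta)$ with $|s-s_0|\le\rho\beta^{-1/2}$. This zero is unique. Let $W_\zeta$ be the set of those $w\in W$ for which $s_0$ exists and lies within $\eta/16$ of $I(w)$. Then
$$\int|W_\zeta|\,d\zeta\le C\beta\eta|W|.$$
With $\psi^*(w):=\phi(w,s_0)$ and $s=s_0+y\beta^{-1/2}$, the remaining integral equals
$$
\beta^{-1/2}\,1_{W_\zeta}\,e^{i\psi^*}\int_{-\rho}^\rho e^{iP_y}\chi\chi_2\,dy,\qquad P_y:=\phi(w,s)-\phi(w,s_0).
$$
For fixed $y$ and $\zeta$, the function $P_y$ is semialgebraic in $w$, and $|P_y|\le\rho^2$. The integrand is thus a product of amplitudes of the kind allowed in Lemma \ref{amp}. By Schur's formula,
$$
|\det(\psi^*)''|=\frac{|\det\psi''|}{|\pa_s^2\psi|}(w,s_0)\ge\frac\Lambda{2\beta}.
$$
We apply Lemma \ref{amp} in dimension $n-1$, with $P=0$, and Minkowski's inequality in $y$. Up to a negligible error, this gives
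$$
\mathcal N(V)\le C\rho^{O(q)}\beta^{-q/2}(\Lambda/\beta)^{-\gamma q}\,\beta\eta|W|.
$$
By \eqref{gam} the powers of $\beta$ cancel, and \eqref{goal} follows.

\subsection{The case where $\beta\eta^2<\rho^4$}

Let $c(w)$ be the left endpoint of $I(w)$, and put
$$
\psi_0(w):=\psi(w,c),\quad\theta(w):=\pa_s\psi(w,c),\quad t:=\eta(\zeta-\theta(w)),\quad\psi^*:=\psi_0-\zeta c.
$$
Substituting $s=c+\eta y$, we find that
$$
V=\eta\,1_W\,e^{i\psi^*}\int_0^{|I(w)|/\eta}e^{i(P_y-ty)}\chi\,dy,\qquad P_y:=\psi(w,s)-\psi_0-\theta\eta y.
$$
By \eqref{der}, $P_y$ and its $y$-derivatives are $O(\rho^4)$. Integration by parts shows that $V$ is negligible where $|t|>T:=\rho^5$. Where $|t|\le T$, the integrand is, for fixed $y$ and $\zeta$, a product of amplitudes as in Lemma \ref{amp}, and the product of their norms is $O(T)$.

The Hessian determinant of $\psi^*$ may well vanish identically. We shall repair this by adding a bounded function of $t$ to the phase. For almost every $w\in W$, put
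$$M:=\psi_0''-\theta c'',\qquad u:=\eta\nabla\theta=-\nabla_wt,$$
so that $(\psi^*)''=M-(t/\eta)c''$. The shear $(w,s)\mapsto(w,c(w)+s)$ has Jacobian $1$, and the chain rule gives
$$
\det\psi''(w,c)=\det\begin{pmatrix}M&\nabla\theta\\{}^t\nabla\theta&\pa_s^2\psi\end{pmatrix}.
$$
Expanding this determinant, we get
$$
\eta^2\det\psi''(w,c)=(\eta^2\pa_s^2\psi+1)\det M-\det(M+u\,{}^tu).
$$
Since $\eta^2|\pa_s^2\psi|\le2\rho^4$, we may split $W$ into two parts and assume that, for a fixed $\iota\in\{0,1\}$,
$$
|\det(M+\iota\,u\,{}^tu)|\ge\Lambda':=\frac{\eta^2\Lambda}{4\rho^4}.
$$
For fixed $w$,
$$
p(t):=\det\big(M-(t/\eta)c''+\iota\,u\,{}^tu\big)
$$
is a polynomial in $t$ of degree at most $n-1$, and $|p(0)|\ge\Lambda'$. This bound on the degree is the source of the exponent $2n/(n-1)$.

For fixed $\zeta$, consider the functions $P_\kappa:=\kappa_1t+\kappa_2t^2/2$ of $w$. They satisfy
$$
P_\kappa''=(\kappa_1+\kappa_2t)\,t''+\kappa_2\,u\,{}^tu.
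$$
At a given point $w$, the function $\kappa\mapsto\det(\psi^*+P_\kappa)''$ is therefore a polynomial of degree at most $n-1$, which takes the value $p(t)$ at $\kappa=(-\iota t,\iota)$. By Lagrange interpolation, if $|t|\le T$, there is a point $\kappa$ of the fixed grid $\{0,T,\dots,(n-1)T\}\times\{0,1,\dots,n-1\}$ such that
\begin{equation}\label{probe}
|\det(\psi^*+P_\kappa)''|\ge C^{-1}|p(t)|.
\end{equation}
Moreover, $|P_\kappa|\le CT^2$.

For dyadic $\delta\le1$, let
$$
W_{\zeta,\delta}:=\{w\in W:|t|\le T,\ \delta\Lambda'\le|p(t)|<2\delta\Lambda'\},
$$
where the upper bound is omitted for $\delta=1$. If $n=1$, only $\delta=1$ occurs, and the powers of $\delta$ below are to be read as $1$. By Lemma \ref{one}(b) and Fubini's theorem,
$$
\int|W_{\zeta,\delta}|\,d\zeta\le CT\delta^{1/(n-1)}\,|W|/\eta.
$$
Since $1/\eta$ is at most a bounded power of $R$, only $O(\log R)$ values of $\delta$ need to be considered. For each of them we split $W_{\zeta,\delta}$ according to the choice of $\kappa$ in \eqref{probe}, and apply Lemma \ref{amp} in dimension $n-1$ with $P=P_\kappa$. Up to a negligible error, the corresponding part $V_\delta$ of $V$ satisfies
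\begin{align*}
\mathcal N(V_\delta)&\le C\rho^{O(q)}\eta^q(\delta\eta^2\Lambda)^{-\gamma q}\,\delta^{1/(n-1)}|W|/\eta\\
&=C\rho^{O(q)}\,\delta^{1/(n-1)-\gamma q}\,\Lambda^{-\gamma q}\eta|W|.
\end{align*}
By \eqref{gam}, the exponent of $\delta$ is non-negative. Summing in $\delta$ we obtain \eqref{goal}, and Theorem \ref{vdc} is proved. \qed

\section{Sharpness of the uniform estimates}\label{sharp}

The phases $\psi=\la|x|^2$ on the unit cube show that the power of $\Lambda$ in \eqref{main} cannot be improved. To see that the range of $q$ is optimal, let $n\ge2$ and
$$
y:=R(|x|-1),\qquad E:=\{0\le y\le1\},\qquad\psi:=y+y^2.
$$
Then $|E|\sim R^{-1}$. The Hessian determinant of a radial function is $\psi_{rr}(\psi_r/r)^{n-1}$, so we may take $\Lambda\sim R^{n+1}$. For $|\xi|\le1/10$, the phase $\psi-\xi\cdot x$ stays in an interval of length $12/5<\pi$, and hence $|\hat v(\xi)|\ge C^{-1}R^{-1}$. Thus \eqref{main} forces $(n+1)\gamma+1/q\le1$, which means that $q\le2n/(n-1)$. The same example disproves the pointwise bound $|\hat v|\le C\Lambda^{-1/2}$.

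The exponents in Theorems \ref{data} and \ref{sets} are already optimal for the paraboloid, as the constant density and Knapp's example show. The constants are uniform for the family $\vp=\delta|x|^2$, $0<\delta\le1$, and by scaling this uniformity fails if $1/(n+1)$ is replaced by a smaller power of $|H|$.

\section{Fourier restriction in the case of semialgebraic densities}

\begin{prop}\label{poly}
Let $\vp$ be a polynomial of degree at most $D$ with $|\vp|\le R^D$ on $[0,1]^d$. Let $f=1_Ae^{i\psi}$ be a chirp of complexity $D$, where $A\subset[0,1]^d$ and $|H|\ge\sigma>0$ on $A$. Then
$$
\|\E f\|_{L^{q_0}(Q_R)}\le CR^\ve\sigma^{-1/(2n)}|A|^{1/q_0}+CR^{-N},
$$
where $C$ depends only on $n,D,\ve$ and $N$.
\end{prop}

\begin{proof}
For almost every $x\in A$, the function $p_x(\tau):=\det(\psi''-\tau\vp'')(x)$ is a polynomial of degree $d$ with leading coefficient $\pm H(x)$. For $\Lambda=2^{-j}\sigma R^d$, $j\ge0$, let
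$$A_{\tau,\Lambda}:=\{x\in A:\Lambda\le|p_x(\tau)|<2\Lambda\},$$
where the upper bound is omitted for $j=0$. By Lemma \ref{one}(b),
$$
\int_{-R}^R|A_{\tau,\Lambda}|\,d\tau\le C(\Lambda/\sigma)^{1/d}|A|.
$$
The union of all but $O(\log R)$ of these sets thus has negligible measure in $(x,\tau)$, and the trivial estimate disposes of it.

We have $q_0=2+2/d$, so $q_0$ is admissible in Theorem \ref{vdc} in dimension $d$, with $\gamma q_0=1/d$. Apply that theorem for fixed $\tau$ to the phase $\psi-\tau\vp$ on $A_{\tau,\Lambda}$, take $q_0$-th powers, and integrate in $\tau$. Up to a factor $CR^{\ve q_0}$ and a negligible error, the result is at most
$$\Lambda^{-1/d}(\Lambda/\sigma)^{1/d}|A|=\sigma^{-1/d}|A|.$$
Since $dq_0=2n$, the claim follows by summing in $\Lambda$.
\end{proof}

We pass from polynomials to smooth functions as follows. Divide $[0,1]^d$ into $O(R^{d\ve})$ cubes of side about $R^{-\ve}$. On each cube, $\vp$ agrees with a Taylor polynomial $\tilde\vp$ of bounded degree, up to an error which is negligible in $C^2$. Let $\tilde H:=\det\tilde\vp''$. In the estimates below, the set where $|\tilde H|$ is smaller than a large negative power of $R$ makes a negligible contribution, since the density carries a positive power of $|H|$. If the Taylor expansion is accurate enough, the rest of the cube splits into $O(\log R)$ semialgebraic sets $A$ on which
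\begin{equation}\label{red}
\sigma\le|\tilde H|<2\sigma\quad\text{and}\quad|H|\sim\sigma,\qquad\text{where }\sigma\le C.
\end{equation}
On these sets we may replace $\vp$ and $H$ by $\tilde\vp$ and $\tilde H$. The number of pieces is harmless, as $\ve$ is arbitrary.

\begin{proof}[Proof of Theorem \ref{data}]
After splitting further into $O(\log R)$ parts, we may assume that $|a|\sim\alpha$ on $A$. By \eqref{layer} and Proposition \ref{poly}, the contribution of $A$ is, up to a negligible error, at most
$$
CR^\ve\alpha\,\sigma^{\frac1{n+1}-\frac1{2n}}|A|^{1/q_0}=CR^\ve\alpha\big(\sigma^{\frac1{n+1}}|A|\big)^{1/q_0}\le CR^\ve\|g\|_{L^{q_0}(\mu)}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{integr}]
By a partition of unity, it suffices to consider $F:=\E(|H|^\theta\eta)$ with $\eta$ smooth. We approximate $\eta$ by Taylor polynomials as well. Since $\sigma^{\theta-1/(2n)}\le C$, the preceding argument gives $\|F\|_{L^{q_0}(Q_R)}\le C_\ve R^\ve$. The corollary follows by summing over dyadic shells, once we know that $|F(z)|\le C|z|^{-c}$ for some $c>0$.

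To see this, let $z=(\xi,\tau)$ be large, and divide $[0,1]^d$ into cubes of side $\ell\sim|z|^{-1/10}$. The amplitude is H\"older continuous, so we may replace it by its value at the center of each cube. The cubes at whose center $|H|\le\ell^{1/2}$ contribute $O(\ell^{\theta/2})$ in total.

Consider any other cube. If $|\tau|$ is small compared to $|\xi|$, one integration by parts shows that the average of $e^{-i(\xi\cdot x+\tau\vp)}$ over the cube is $O((\ell|z|)^{-1})$. Otherwise $|\tau|\sim|z|$, and some second directional derivative of $\vp$ has modulus at least $C^{-1}\ell^{1/2}$ on the cube. By van der Corput's lemma, the average is then $O(\ell^{-5/4}|z|^{-1/2})$.
\end{proof}

\section{Fourier restriction on semialgebraic sets}\label{arbitrary}

To prove Theorem \ref{sets}, we shall show that the norm of the operator in question can be tested on chirps. The norm is computed by power iteration. The iterates are oscillatory integrals with semialgebraic data, and the main point is to decompose them into chirps without losing anything to cancellation. For this purpose we let all phases depend on a factor $\la\in J:=[1/2,2]$.

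Let $\rho=R^\kappa$ with $0<\kappa<1$. We call a function $G(x,\la)$ on $Q_R\times J$ \emph{tame at scale $\rho$} if there is an exponent $C_0$ with the following property. For every $N$, we can write
\begin{equation}\label{tame}
G(x,\la)=\sum_jb_j(g(x),\la)\,e^{i\la\vartheta_j(x)}+O(R^{-N})
\end{equation}
for almost every $x$ and every $\la$, where
\begin{itemize}
\item $g:Q_R\to[0,1]^l$ and $\vartheta_j$ are semialgebraic, and $|\vartheta_j|\le CR^{C_0}$;
\item $b_j$ vanishes for $\la$ near the endpoints of $J$, and $|\pa^\alpha b_j|\le CR^{C_0}\rho^{|\alpha|}$ for $|\alpha|\le N$.
\end{itemize}
The number of terms, $l$, the complexities and $C$ may depend on $N$, but not on $R$. The exponent $C_0$ does not depend on $N$. In the next two lemmas, the constants in the conclusion depend only on $\kappa$, the dimension and the constants in the hypothesis. We call $b_j(g,\la)$ an \emph{amplitude at scale $\rho$}. Sums and products of amplitudes are again amplitudes.

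Tameness is clearly preserved by adding dummy variables, and by multiplication with $1_Ye^{i\la\vartheta}$, where $Y$ and $\vartheta$ are semialgebraic and $|\vartheta|$ is at most a fixed power of $R$. The following lemma is proved in the Appendix.

\begin{lemma}\label{closure}
If $G(x,s,\la)$ is tame at scale $\rho$, then $\int_{-R}^RG(x,s,\la)\,ds$ is tame at scale $\rho^2$.
\end{lemma}

We shall need the Yomdin--Gromov lemma in its triangular form (\cite{BN}; see also \cite{Bu}).

\smallskip
\noindent(YG) \emph{Let $Y\subset Q_R\subset\RR^k$ and $g:Y\to[0,1]^l$ have bounded complexity, and let $m$ be bounded. Up to a null set, $Y$ is covered by the images of boundedly many maps $\Phi:(0,1)^k\to Y$ of bounded complexity, such that $R^{-1}\Phi$ and $g\circ\Phi$ have bounded $C^m$-norms. Moreover, the $i$-th component of $\Phi$ depends only on the first $i$ variables and is strictly increasing in the $i$-th.}
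\smallskip

We write $\|G\|$ for the norm in $L^2(dx\,d\la)$.

\begin{lemma}\label{nocanc}
Let $G$ be tame at scale $\rho$, and supported in $A\times J$, where $A\subset[0,1]^d$ is semialgebraic. For every $\la$, the function $G(\cdot,\la)$ is, up to a negligible error, a sum of $O(\rho^{3d})$ terms $a_k1_{E_k}e^{i\psi_k}$. Here $1_{E_k}e^{i\psi_k}$ is a chirp of bounded complexity, $E_k\subset A$, the function $a_k$ has semialgebraic real and imaginary parts, and
$$
\sum_k\sup|a_k|\,|E_k|^{1/2}\le C\rho^{3(d+1)/2}\|G\|+\text{\rm negligible}.
$$
\end{lemma}

\begin{proof}
Start from \eqref{tame} with $N$ large. Join the indices $i$ and $j$ if $|\vartheta_i(x)-\vartheta_j(x)|\le\rho^2$. The set $A$ splits into boundedly many semialgebraic sets $Y$ on each of which this graph does not depend on $x$. On $Y$, we collect the terms of each connected component $\nu$ into a single term $B_\nu e^{i\la\vartheta_\nu}$. Within a component the phases differ by $O(\rho^2)$, so $B_\nu$ is an amplitude at scale $\rho^2$.

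If $i$ and $j$ lie in different components, integration by parts in $\la$ shows that
$$\int b_i\overline{b_j}\,e^{i\la(\vartheta_i-\vartheta_j)}\,d\la$$
is negligible, since the original amplitudes are at scale $\rho$. Therefore
\begin{equation}\label{orth}
\sum_\nu\|1_YB_\nu\|^2\le\|G\|^2+\text{negligible}.
\end{equation}

Fix $B=B_\nu=b(g,\la)$, and apply (YG) to $g$ on $Y$. Divide the domain of each chart $\Phi$ into cubes $Q$ of side about $\rho^{-3}$, and let $I\subset J$ be an interval of length $\rho^{-3}$ containing the given $\la$. On $Q\times I$, the functions $B\circ\Phi$ and $\det\Phi'$ agree, up to negligible errors, with Taylor polynomials $p$ and $j$ of bounded degree. By compactness, polynomials of bounded degree satisfy
$$
\sup_{Q\times I}|p|^2\int_Q|j|\le\frac C{|I|}\int_{Q\times I}|p|^2|j|.
$$
Since $\Phi$ is injective, this yields
$$
\sup_{Q\times I}|p|^2\,|\Phi(Q)|\le C\rho^3\int_I\int_{\Phi(Q)}|B|^2\,dx\,d\la'+\text{negligible}.
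$$
Now take $a_k:=p(\Phi^{-1}(\cdot),\la)$ and $\psi_k:=\la\vartheta_\nu$, and let $E_k$ be the part of $\Phi(Q)$ not covered by earlier charts. The claim follows from \eqref{orth} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sets}]
If $|X|\le1$, then \eqref{ST} follows from the bound $|\widehat{g\,d\mu}|\le C\|g\|_{L^2(\mu)}$. So let $|X|\ge1$. By the reduction leading to \eqref{red}, we may assume that $\vp$ is a polynomial of bounded degree and size, and that $g$ is supported in a semialgebraic set $A$ on which $|H|\sim\sigma\le C$. Define
$$
T_\la:L^2(A)\to L^2(X),\qquad T_\la f(z):=\E f(\la z),
$$
and put $\Theta:=(|X|^2/\sigma)^{1/(n+1)}$, so that $\Theta\ge C^{-1}$. We have to prove that $\|T_1\|^2\le CR^\ve\Theta$, and we may assume that $\|T_1\|\ge1$.

Let $f=1_Ee^{i\psi}$ be a chirp with $E\subset A$. By H\"older's inequality and Proposition \ref{poly}, up to a negligible error,
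$$
\|T_\la f\|_2\le CR^\ve(|X|/\sigma)^{\frac1{2n}}|E|^{\frac{n-1}{2n}}.
$$
Trivially, $\|T_\la f\|_2\le|X|^{1/2}|E|$. The geometric mean of these bounds, with weights $n/(n+1)$ and $1/(n+1)$, gives
$$
\|T_\la f\|_2\le CR^\ve\Theta^{1/2}|E|^{1/2}+\text{negligible}.
$$
By \eqref{layer}, this extends to the terms in Lemma \ref{nocanc}, with an extra factor $\sup|a_k|$. Consequently, if $G$ is supported in $A\times J$ and is tame at a scale $\rho$ with $\rho^{3n/2}\le R^\ve$, then
\begin{equation}\label{test}
\|T_\la G(\cdot,\la)\|_2\le CR^{2\ve}\Theta^{1/2}(\|G\|+1)\qquad\text{for all }\la\in J.
\end{equation}

Fix an integer $m\ge1/\ve$, and a function $\omega\in C_0^\infty(1/2,2)$ which equals $1$ near $1$. For $z\in X$, let
$$
G_0^z(x,\la):=\omega(\la)1_A(x)e^{i\la z\cdot(x,\vp(x))},\qquad G_{k+1}^z:=T_\la^*T_\la G_k^z.
$$
The function $G_0^z$ is tame at every scale $R^\kappa$. The passage from $G_k^z$ to $G_{k+1}^z$ consists of multiplications which preserve tameness, and of $2n-1$ integrations. By Lemma \ref{closure}, if $\kappa$ is small enough in terms of $n,m$ and $\ve$, then \eqref{test} applies to $G_0^z,\dots,G_m^z$, uniformly in $z$. Thus, for $k<m$,
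$$
\|G_{k+1}^z\|^2=\int_J\langle T_\la G_k^z,T_\la G_{k+1}^z\rangle\,d\la\le CR^{4\ve}\Theta\,(\|G_k^z\|+1)(\|G_{k+1}^z\|+1).
$$
Since $\Theta\ge C^{-1}$, we conclude that $\|G_m^z\|\le C(R^{4\ve}\Theta)^m$. It follows that
\begin{align*}
\int_J|\omega|^2\|T_\la\|^{4m+2}\,d\la&\le\int_J|\omega|^2\,{\rm tr}\,(T_\la^*T_\la)^{2m+1}\,d\la\\
&=\int_X\|G_m^z\|^2\,dz\le CR^n(R^{4\ve}\Theta)^{2m}.
\end{align*}
Finally, comparing kernels gives $\|T_\la-T_1\|\le CR^{1+n/2}|\la-1|$. Hence $\|T_\la\|\ge\|T_1\|/2$ on an interval of length $C^{-1}R^{-1-n/2}$ around $1$. Therefore
$$\|T_1\|^{4m}\le CR^{2n}(R^{4\ve}\Theta)^{2m},$$
that is, $\|T_1\|^2\le CR^{(4+n)\ve}\Theta$. As $\ve$ is arbitrary, the theorem follows.
\end{proof}

\section{Appendix: Proof of Lemma \ref{closure}}

It suffices to treat a single term $b(g(x,s),\la)e^{i\la\vartheta(x,s)}$ of \eqref{tame}, where $b$ has a large number $m$ of controlled derivatives.

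We first remove the oscillation. For fixed $x$, divide $[-R,R]$ into boundedly many intervals, on each of which $\vartheta$ is constant, or continuous and strictly monotone. On an interval of the second kind we use $c=\vartheta$ as the variable, and apply Lemma \ref{one}(a) to the functions $c\mapsto s(c)$ and $c\mapsto g(x,s(c))$. Let $\vartheta_1(x),\dots,\vartheta_r(x)$ be a list of all the exceptional points which arise, together with the values of $\vartheta$ on the intervals of the first kind. Allowing repetitions, we may take $r$ bounded and the $\vartheta_j$ semialgebraic, with $|\vartheta_j|\le CR^{C_0}$.

Let $\chi\in C_0^\infty(-1,1)$ equal $1$ on $[-1/2,1/2]$, and put $\chi_j:=\chi((\vartheta-\vartheta_j)/\rho^2)$. Then
$$
1=\prod_{j\le r}(1-\chi_j)+\sum_{j\le r}\chi_j\prod_{i<j}(1-\chi_i).
$$
The first product vanishes on the intervals of the first kind. On the others, it leads to integrals
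$$
\int e^{i\la c}\,b(g(x,s(c)),\la)\,s'(c)\prod_j(1-\chi_j)\,dc,
$$
whose amplitudes vanish within $\rho^2/2$ of all the exceptional points, the endpoints included. Each derivative in $c$ therefore gains a factor $\rho\cdot\rho^{-2}$. After $m-1$ integrations by parts, these integrals are $O(R^{2C_0+1}\rho^{1-m})$, which is negligible.

The $j$-th of the remaining terms equals $e^{i\la\vartheta_j(x)}$ times the integral in $s$ of
$$
b(g,\la)\,e^{i\la(\vartheta-\vartheta_j)}\chi_j\prod_{i<j}(1-\chi_i).
$$
This is an amplitude at scale $\rho^2$. To see this, add to $g$ the functions $(\vartheta-\vartheta_i)/\rho^2$, truncated to $[-1,1]$ and mapped affinely to $[0,1]$.

It remains to show that the integral in $s$ of an amplitude $\tilde b(\tilde g(x,s),\la)$ at scale $\rho^2$ is again such an amplitude. Apply (YG) to $\tilde g$, with $s$ as the last variable. This gives boundedly many charts
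$$\Phi_i(y,t)=(x_i(y),s_i(y,t)),$$
where $x_i$ is injective and $s_i$ is increasing in $t$. For almost every $x$, their images cover almost all of $\{x\}\times[-R,R]$.

If $x=x_i(y)$, consider the set of those $t$ for which $\Phi_i(y,t)$ is not covered by an earlier chart. Apart from finitely many points, it is a union of boundedly many intervals $(t',t'')$, whose endpoints are semialgebraic functions of $x$. The contribution of such an interval is $B_i(y,t'',\la)-B_i(y,t',\la)$, where
$$
B_i(y,t,\la):=\int_0^t\tilde b(\tilde g(\Phi_i(y,u)),\la)\,\pa_us_i(y,u)\,du.
$$
By the chain rule, $|\pa^\alpha B_i|\le CR^{C_0+1}\rho^{2|\alpha|}$ for $|\alpha|\le m-1$. In particular, $B_i$ extends to the closed cube, with the loss of at most one more derivative. The arguments $y=x_i^{-1}(x)$, $t'$ and $t''$ are semialgebraic functions of $x$ with values in the unit cube. For $x$ outside the image of $x_i$, we set them equal to $0$. Thus every contribution is an amplitude at scale $\rho^2$, with $C_0+1$ in place of $C_0$. Since $m$ is arbitrary, the lemma is proved. \qed

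\end{document}
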